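\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Lb}{\mathcal L}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Asymptotic Expansion of the Quantum Invariants\\
of Three-Manifolds in Chern-Simons Feynman Integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
For every compact, simple, simply connected gauge group and every closed
oriented three-manifold, we prove that the large level asymptotics of the
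Witten-Reshetikhin-Turaev invariant is given to all orders by Chern-Simons
Feynman integrals, up to one constant factor for each component of the moduli
space of flat connections. Wilson lines are allowed, and the flat connections
may be non-isolated, degenerate or reducible.
\end{abstract}

\tableofcontents

\section{Introduction}

Witten \cite{Wi1} evaluated the Chern-Simons integral in two ways. The exact
evaluation led to the \emph{quantum invariants} of Reshetikhin and Turaev
\cite{Tu}. The perturbative one is a sum of \emph{Feynman integrals} around
flat connections. These integrals were defined by Axelrod and Singer \cite{AS}
for acyclic connections, by Bott and Taubes \cite{BT} for knots in $\R^3$, and
in \cite{BC,CM,MW} in the presence of zero modes. Witten predicted that the
second evaluation is the asymptotic expansion of the first. Expansions of the
quantum invariants have been obtained for lens spaces and torus bundles
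\cite{Je}, finite order mapping tori \cite{An}, surgeries on the figure-eight
knot \cite{ChM} and Seifert homology spheres \cite{AH}. These works do not
identify the higher coefficients with Feynman integrals. For links in $\R^3$,
Poirier and Lescop compared the two sides up to a change of coupling constant
\cite{Le1}; see also \cite{CFG}.

Mitoma and Nishikawa \cite{MN} gave a rigorous model of the quadratic part of
the integral around an acyclic connection, using a Gaussian convergence factor
in the manner of It\^o. Our aim is to keep the cubic term, to drop acyclicity,
and to prove Witten's prediction. We also use a Gaussian factor. Ours is built
from Wilson lines, so that it has a meaning in the exact theory as well.

Let $G$ be a compact, simple, simply connected Lie group with dual Coxeter
number $h^\vee$, and put $r=k+h^\vee$, where $k$ is the level. Let $M$ be a
closed connected oriented three-manifold with a $2$-framing \cite{At}, and
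$L\subset M$ a framed link coloured by fixed representations. We write
$Z_r(M,L)$ for the quantum invariant, normalized by $Z_r(S^2\times S^1)=1$,
and $\M$ for the moduli space of flat $G$-connections on $M$.

A \emph{probe} $K$ is a framed link disjoint from $L$, together with real
valued virtual characters $K_1,\dots,K_m$ of $G$, each assigned to a component.
Evaluation on holonomies gives a map $K:\M\to\R^m$. A polynomial in the $K_i$
is a linear combination of colourings of the probe. At a fixed level the $K_i$
have finite real spectrum in the Verlinde algebra, so any function of them can
be inserted. We set
\begin{equation}\label{eq:W}
 W_r(t)=Z_r\big(M,L\cup e^{-r|K-t|^2}\big),\qquad\text{so that}\qquad
 Z_r(M,L)=\Big(\frac r\pi\Big)^{m/2}\int_{\R^m}W_r(t)\,dt .
\end{equation}
Call $\rho\in\M$ \emph{regular} if its centralizer is the centre of $G$ and
$dK$ is injective on $H^1(M;\operatorname{ad}\rho)$. Nothing is assumed about
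the size of this group or about the smoothness of $\M$. For regular $\rho$,
Section~\ref{s:pert} defines a formal series $\W(\rho;s,g)$ in the coupling
constant $g$, with $s\in\R^m$. It is the sum of all Feynman graphs around
$\rho$ with $L$ and the Gaussian factor at $t=K(\rho)+gs$ inserted, integrated
over the zero modes.

\begin{theorem}\label{t:1}
Suppose that every $\rho\in K^{-1}(t_0)$ is regular. Then this set is finite,
and uniformly for $t$ near $t_0$,
\[
 W_r(t)=\sum_{K(\rho)=t_0}e^{2\pi i r\Phi_\rho(t)}a_\rho(t,r)+O(r^{-\infty}),
 \qquad a_\rho\sim\sum_{j\ge0}a_{\rho,j}(t)\,r^{-j},
\]
where the smooth functions $\Phi_\rho$ and $a_{\rho,j}$ have the following
properties.

$(1)$ $\operatorname{Im}\Phi_\rho(t)\ge c\operatorname{dist}(t,K(\mathcal U))^p$
for some $c,p>0$ and a small neighbourhood $\mathcal U$ of $\rho$ in $\M$.

$(2)$ For every $\sigma\in\M$ near $\rho$, the substitution $t=K(\sigma)+gs$,
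$r=g^{-2}$ turns the Taylor expansion of the term indexed by $\rho$ into
\[
 C(\sigma)\,e^{2\pi i r\,CS(\sigma)}\;\W(\sigma;s,g).
\]
Here $C(\sigma)\ne0$ is independent of $r$ and $s$, and the same constant
serves for $L$ and for the empty link.
\end{theorem}

To reach all flat connections, we remove their automorphisms by a connected
sum. Let $M_0=(S^2\times S^1)\#(S^2\times S^1)$, and fix a flat connection
$\rho_0$ on $M_0$ with dense holonomy.

\begin{theorem}\label{t:2}
For every $(M,L)$ there are probes $K^0\subset M_0$ and $K^1\subset M\#M_0$
such that, with $t^0=K^0(\rho_0)$,
\begin{equation}\label{eq:all}
 Z_r(M,L)=\frac{Z_r(S^3)}{W_r^{M_0}(t^0)}\Big(\frac r\pi\Big)^{m_1/2}
 \int_{\R^{m_1}}W_r^{M\#M_0}(t^0,t^1)\,dt^1,
\end{equation}
and Theorem~$\ref{t:1}$ applies to the denominator and at every point of the
domain of integration. Consequently $Z_r(M,L)$ is determined modulo
$O(r^{-\infty})$ by the Chern-Simons values, the Feynman series $\W$ of
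$M\#M_0$ and $M_0$, and one non-zero constant for each component of $\M$.
\end{theorem}

The remaining constants are the one-loop determinants, which \cite{MN} also
divides out. We do not evaluate them in terms of torsion and spectral flow. Nor
do we compare the connected sum with other ways of fixing the residual gauge
symmetry at a reducible connection.

Section~\ref{s:pert} defines the Feynman series. Section~\ref{s:glue} cuts it
along a surface. The product form of the propagator used there follows
Kuperberg-Thurston and Lescop \cite{Le2}, and the result is an instance of the
programme of \cite{CMR}. Section~\ref{s:graph} proves the skein relations, and
Section~\ref{s:var} studies the dependence on $\rho$, as \cite{MW} does for
closed manifolds. Section~\ref{s:curve} gives a semiclassical model of the
exact theory; for $SU(2)$ this point of view is due to \cite{ChM,De}.
Section~\ref{s:exp} proves the theorems and Section~\ref{s:ex} gives examples.

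We call a sequence \emph{negligible} if it is $O(r^{-\infty})$, and a quantity
\emph{classical} if it does not depend on $r$ or $g$.

\section{Perturbation series}\label{s:pert}

Let $\langle\,,\rangle$ be $i/2\pi$ times the basic inner product on $\g$, and
$\mathfrak c$ the inverse tensor. Then
\[
 2\pi i\,CS(A)=\int\tfrac12\langle A,dA\rangle+\tfrac16\langle A,[A,A]\rangle .
\]
We use the Feynman rules of $\exp(2\pi i g^{-2}CS(\rho+ga))$, with the signs of
\cite{AS}, and write $E=\operatorname{ad}\rho$.

Let $C_n$ be the compactified configuration space of $n$ points \cite{AS}.
Thus $C_2$ is the blow-up of the diagonal. Let $\varrho$ be a defining function
of its boundary. A form on $C_2$ is \emph{mild} if it is a smooth form plus a
remainder of the following kind: it is smooth in the interior, and its
coefficients, in a coframe containing $d\varrho/\varrho$ in place of
$d\varrho$, are $O(\varrho^\delta)$ for every $\delta<1$, as are all their
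derivatives along vector fields tangent to the boundary.

On $C_n$, each $\varrho$ pulls back to a product of boundary defining functions
$\varrho_F$. Hence, in a product of mild forms, every $d\varrho_F/\varrho_F$ is
accompanied by $O(\varrho_F^\delta)$. Such products are integrable and obey
Stokes' theorem. Their integrals along $C_3\to C_2$ are again mild, with
boundary value the sum of the integrals over the two faces above
$\partial C_2$. Indeed, where these faces meet we have
$\varrho=\varrho'\varrho''$, and the error
$O((\varrho'\varrho'')^\delta)\,d\varrho'/\varrho'$ integrates to
$O(\varrho^\delta\log\varrho)$. Radial integration shows that the mild forms
whose boundary value is \emph{basic}, that is, pulled back from the diagonal,
compute the cohomology of $M\times M$.

We allow $L$ to be a ribbon graph. Its coupons are shrunk to points, where the
edges arrive along standard distinct directions of a frame, and are labelled by
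invariant tensors. Assume $H^0(M;E)=0$. A \emph{gauge} consists of:
\begin{itemize}
\item a metric, and a metric connection $\nabla^M$ for which the frames along
the Wilson lines are parallel; we write $\omega_0$ for its global angular form
on $\partial C_2$;
\item closed forms $\alpha_j$, $\beta^j$ representing dual bases of $H^1(M;E)$
and $H^2(M;E)$;
\item a \emph{propagator}: a mild $E\boxtimes E$-valued $2$-form $\omega$, odd
under exchange of the points, with boundary value
$\omega_0\mathfrak c+\omega_1$, where $\omega_1$ is basic. We require that
$d\omega$ be the signed sum of the $\alpha_j\otimes\beta^j$ and
$\beta^j\otimes\alpha_j$ that represents the diagonal.
\end{itemize}
We take $\alpha_j$ and $i\omega$ real. Gauges exist by the K\"unneth formula.
Any two are joined by a \emph{family}, meaning data of the same kind over
$M\times[0,1]$. Indeed, the obstruction is a symmetric tensor $s^{jk}$ in
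$H^1\otimes H^1$, and it is removed by adding $\pm s^{jk}d\tau\wedge\alpha_k$
to $\beta^j$, where $\tau\in[0,1]$.

For $y\in H^1(M;E)$ put $\alpha(y)=\sum y_j\alpha_j$ and
\begin{equation}\label{eq:Z}
 Z(L;y)=e^{b(g^2)\,cs(\nabla^M)}\sum_\Gamma
 \frac{g^{v(\Gamma)}}{|\operatorname{Aut}\Gamma|}\int_{C_\Gamma}w_\Gamma .
\end{equation}
The graph $\Gamma$ has $v(\Gamma)$ vertices, which are either trivalent and
range over $M$, or univalent and range over $L$. It may also have free legs,
each attached to a vertex. In $w_\Gamma$, edges carry $\omega$, loop edges
$\omega_1$, legs $\alpha(y)$, and trivalent vertices$\langle\cdot,[\cdot,\cdot]\rangle$. Along $L$ one composes the parallel
transports of $\rho$ with the inserted elements of $\g$. The prefactor is the
counterterm of \cite{AS}: $b$ is a universal series and $cs$ is the
Chern-Simons integral of $\nabla^M$ in the $2$-framing.

\begin{lemma}\label{l:stokes}
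In a family of gauges, $Z(L;y)$ changes by $\sum_j\partial R^j/\partial y_j$,
where $R^j$ is the sum over graphs with one extra leg $\beta^j$, integrated
over $C_\Gamma\times[0,1]$.
\end{lemma}

\begin{proof}
Apply Stokes' theorem. The term $d\omega$ cuts an edge into legs $\alpha_j$ and
$\beta^j$, which gives the divergence. The faces cancel as in \cite{AS,BC,BT};
we recall why. Where vertices collide, $E$ is trivialized, and each collapsing
edge carries $\omega_0\mathfrak c$ or $\omega_1$. Only the $\omega_0$-edges
depend on the infinitesimal configuration.

The principal faces cancel by the Jacobi identity and the commutation relations
in the colours. The faces where a single vertex slides into a coupon cancel
because the label is invariant. Any other face vanishes for dimension reasons
if a collapsing vertex meets no $\omega_0$-edge, if a trivalent one meets only
one, or if a component of the $\omega_0$-graph can be translated. If a
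trivalent vertex $x$ meets exactly two, with other ends $x',x''$, the face
vanishes by Kontsevich's reflection $x\mapsto x'+x''-x$.

There remain collapses of entire components of $\Gamma$. On $L$ the frame is
parallel, so their form is pulled back from the space of infinitesimal
configurations, whose dimension is too small. Away from $L$ they give a
universal multiple of the Pontryagin form, which the counterterm cancels.
\end{proof}

Now put $\hat K=(K-K(\rho))/g$ and insert $e^{i\xi\cdot\hat K}$, as a power
series in $\xi\in\R^m$ whose coefficients are colourings of the probe. Each
vertex on the probe carries a factor $g$ and differentiates the inserted class
function once. So the only connected contributions of order $g^0$ are a leg
attached to the probe and an edge with both ends on it. These exponentiate, and
\begin{equation}\label{eq:gauss}
 Z(L\cup e^{i\xi\cdot\hat K};y)=e^{i\xi\cdot dK(y)+i\ell(\xi)}
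 \sum_{j\ge0}g^jp_j(y,\xi),
\end{equation}
where $\ell$ is a real quadratic form and the $p_j$ are polynomials. For
regular $\rho$ we define, term by term,
\begin{equation}\label{eq:def}
 \W(\rho;s,g)=\mathrm{const}\cdot\int dy\int d\xi\;
 e^{-|\xi|^2/4-i\xi\cdot s}\,Z(L\cup e^{i\xi\cdot\hat K};y).
\end{equation}
The inner integral inserts $e^{-|\hat K-s|^2}$. It has Gaussian decay in $y$
because $dK$ is injective. The constant is chosen so that $\W=1$ when $s=0$,
$g=0$ and $L=\emptyset$. The $R^j$ are averages over $\tau$ of expressions of
the form \eqref{eq:gauss}. Hence $\W$ is independent of the gauge, and so is
invariant under isotopy.

\section{Gluing formula}\label{s:glue}

Let $S$ be a closed oriented surface, possibly disconnected, with a flat
connection such that $H^0(S;E)=0$. The space $V=H^1(S;E)$ has the symplectic
form $\Omega=\int_S\langle\,,\rangle$. Let $\Pi\in V\otimes V$ be its inverse,
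signed so as to represent the diagonal. Write $u$ for the last coordinate on
$S\times\R$.

A \emph{collar gauge} consists of a translation invariant metric connection and
$2$-framing, a linear choice $\iota(y)$ of closed representatives of $y\in V$,
and a closed propagator $\omega_S$ pulled back from $C_2(S\times\R)/\R$. We
require, for some $R$,
\[
 \omega_S=\pm\tfrac12(\iota\otimes\iota)\Pi\qquad\text{when }\pm(u_1-u_2)\ge R .
\]
Such a propagator exists: the obstruction in
$H^3_c(S\times S\times\R)=V\otimes V$ is the difference between $\Pi$ and the
diagonal class.

A \emph{piece} is a three-manifold $N$ with end $S\times[0,\infty)$ and a flat
connection such that $H^0(N;E)=H^2(N;E)=0$. Handlebodies and cylinders are
examples. Then $\Lambda=H^1(N;E)$ is a Lagrangian subspace of $V$. Choose a
transverse Lagrangian $\Lambda^c$, and let $\Sigma_N$ be the symmetric tensor
with $\Theta=\frac12\Pi+\Sigma_N\in\Lambda^c\otimes\Lambda$. A gauge on $N$ has
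closed legs $\alpha(y)$, $y\in\Lambda$, equal to $\iota(y)$ on the end. Its
propagator is closed, and
\[
 \omega=\begin{cases}
 \omega_S+(\iota\otimes\iota)\Sigma_N&\text{if both points are far out,}\\
 (\iota\otimes\alpha)\Theta&\text{if the first is far out, more than $R$ beyond
 the second.}\end{cases}
\]
The cohomology $H_c^*(N\times N;E\boxtimes E)$ is concentrated in degree $4$.
So such gauges exist, and any two with the same collar gauge and $\Lambda^c$
are joined by a family of the same kind.

\begin{lemma}\label{l:cluster}
Suppose that some vertices lie in the cylinder, separated by gaps longer than
$R$ from the other vertices, from the Wilson lines and from the compact part of
$N$. Then $w_\Gamma$ vanishes at this configuration, also in a family.
\end{lemma}

\begin{proof}
Every edge crossing a gap is a sum of products of $1$-forms, the factor on the
side of our vertices being pulled back from $S$. So these vertices contribute a
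form of top degree in their own positions, independent of the family parameter.
Its contraction with their simultaneous translation is zero. Hence it vanishes.
\end{proof}

The integrands on a piece therefore have compact support, and by
Lemma~\ref{l:stokes} the sum \eqref{eq:Z} is independent of the gauge for fixed
data on the end. It is a series of polynomials on $\Lambda$.

Let $D$ be the Weyl algebra of polynomials on $V$, with the Moyal product of
$\Pi$. For $x\in V$ let $T_x$ be the linear element with
$[T_x,\cdot\,]=\partial_x$. With $S$ oriented as the boundary of $N$, we have
$[T_x,T_{x'}]=-\Omega(x,x')$. The algebra $D$ acts on a Schwartz space $\Sc$
and on tempered distributions $\Sc'$. This representation is unique up to an
isomorphism that is unique up to a scalar. Let $\delta_\Lambda\in\Sc'$ be
annihilated by the linear functions vanishing on $\Lambda$. Extend $Z(L;y)$ to
$V$, constantly along $\Lambda^c$, and define the \emph{state}
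\[
 \psi_N=Z(L;\cdot)\,\delta_\Lambda\in\Sc'[[g]] .
\]
It is defined up to a classical factor. Changing $\Lambda^c$ adds some
$s^{jk}\alpha_j\otimes\alpha_k$ to $\omega$, and so applies
$\exp(\frac12s^{jk}\partial_j\partial_k)$ to $Z$. By Wick's formula this is
exactly the change in the polynomial that represents a fixed element of
$D\delta_\Lambda$. Thus $\psi_N$ does not depend on $\Lambda^c$.

For $N=S\times\R$ we take $\Lambda^c$ antidiagonal. Then $Z$ is an element of
$D[[g]]$, and $\psi_N$ is its Schwartz kernel. With the same collar gauge at
both ends we call this element $j(L)$; by Lemma~\ref{l:cluster},
$j(\emptyset)=1$. With two collar gauges and no Wilson line we get a
\emph{transition} $U=1+O(g)$.

\begin{proposition}\label{p:glue}
$(1)$ Stacking cylinders multiplies their elements of $D[[g]]$, and attaching a
cylinder to a piece acts on its state.

$(2)$ Let $M=N'\cup_SN$, and choose Schr\"odinger coordinates $(y,x)$, with
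$y\in\Lambda\cap\Lambda'=H^1(M;E)$. In a suitable gauge,
$Z(L;y)=\mathrm{const}\cdot\int\psi_{N'}(y,x)\psi_N(y,x)\,dx$. Here the
integral is a Fresnel integral and the constant is classical and non-zero.
\end{proposition}

\begin{proof}
Fix an order in $g$ and join the two parts by a long neck. By
Lemma~\ref{l:cluster}, every vertex of a contributing configuration stays
within a bounded distance of one of the two parts. The edges across the neck
have product form. So the sum is the product of the two graph sums, with their
legs contracted by the tensor on the neck.

In (1), use $\frac12\Pi$ for two cylinders. For a cylinder attached to $N$, use
$\Theta$, and add $\Sigma_N$ to the propagator of the cylinder. The resulting
contractions are Wick's formulas for the Moyal product and for the action on
$D\delta_\Lambda$.

In (2), put $Y=\Lambda\cap\Lambda'$ and split $V=(Y\oplus Y^*)\oplus V_1$, with
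$\Lambda=Y\oplus\Lambda_1$ and $\Lambda'=Y\oplus\Lambda_1'$. Use the complement
$Y^*\oplus\Lambda'_1$ on $N$ and $Y^*\oplus\Lambda_1$ on $N'$. The two
propagators then agree on $V_1$. On the neck they differ by
$\sum(\iota y_j^*\otimes\alpha_j+\alpha_j\otimes\iota y_j^*)$, for suitable
dual bases. Interpolate by multiplying $\iota y_j^*$ by a function $f(u)$ that
rises from $0$ to $1$ in the middle of the neck. This gives a gauge on $M$ with
$\beta^j=\pm df\wedge\iota y_j^*$. No $du$ appears in the added term, so
Lemma~\ref{l:cluster} still holds. Across the neck only the $V_1$-part of
$\Theta$ survives, and contraction with it is the normalized Fresnel integral.
\end{proof}

\section{Wilson graphs}\label{s:graph}

Regard the ribbon category of the quantum group as a deformation of
$\operatorname{Rep}G$, with parameter $h=1/r$. We choose between it and its
mirror image so that, to first order in $h=g^2$, a crossing change agrees with
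the one-edge graph.

\begin{proposition}\label{p:skein}
There is a series $h(g^2)=g^2+O(g^6)$ such that the graph sums on all pieces
satisfy the skein relations of the quantum group with parameter $h(g^2)$. A
knot coloured by a representation corresponds to the knot coloured by its
deformation.
\end{proposition}

\begin{proof}
We first show that the graph sums are local. Take a ball whose boundary meets
$L$ transversally, and stretch this boundary into a long neck $S^2\times I$
with straight strands. Trivialize $E$ on the ball and take the legs to vanish
there.

We may assume that on the ball and the neck, $\omega$ is $\mathfrak c$ times a
scalar propagator that does not depend on the exterior. On the neck we take it
pulled back from the quotient by translations. We may also assume that
$\omega=\zeta(x_1)$ does not depend on $x_2$ when $x_2$ lies inside and $x_1$
is more than $R$ further out, and that on the neck $\zeta$ is $\mathfrak c$
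times an area form of $S^2$. To arrange this, let $*$ be the centre of the
ball, and choose $\zeta$ cohomologous to $\omega(\cdot,*)$. The set of pairs
with a point in the ball retracts onto $(N\times*)\cup(*\times N)$. There the
difference between $\omega$ and the desired form is exact, and we subtract the
differential of a cut-off primitive.

As before, the integrand vanishes when a group of vertices is isolated in the
neck, so the sum factorizes. An edge across the neck gives a $0$-form on the
inner side, which leaves the inner integrand short of top degree. Hence no such
edge occurs. So $Z$ is the contraction of an outer tensor with an
\emph{inner tensor}. The latter is a $G$-invariant tensor in the colours of the
strands, is a series in $g^2$, and depends only on data in the ball.

Consider $\C[[g^2]]$-linear combinations of ribbon graphs in a cube, modulo
those that give zero in every exterior. By isotopy invariance they form a
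ribbon category. Single coupons realize all inner tensors, since they do so
modulo $g$. Closing a coupon by a second one is a perfect pairing modulo $g$.
So the morphism spaces are free, and the category is a flat deformation of
$\operatorname{Rep}G$.

By Drinfeld's theorem \cite{Dr}, such a braided deformation is equivalent to
that of the quantum group after a substitution $h=h(g^2)$, by an equivalence
that is the identity modulo $g^2$. The twist is determined by the braiding and
its classical value. Reversing the orientation changes $g^2$ into $-g^2$ and
$h$ into $-h$, so the series $h$ is odd.
\end{proof}

Let $\A$ be the skein algebra of a closed connected surface $\Sigma$, with
coefficients germs of holomorphic functions of $h$. By the Peter-Weyl theorem,
$\A/h\A$ is the coordinate ring of the complex character scheme of $\Sigma$.
Let $X$ be the manifold of flat $G$-connections on $\Sigma$ whose centralizer
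is the centre, and put $\dim X=2n$. For $\rho\in X$ we obtain a homomorphism
\begin{equation}\label{eq:j}
 j_\rho:\A\to D[[g]],\qquad j_\rho(a)=a(\rho)+g\,da+O(g^2).
\end{equation}
The state of a handlebody $H$ is annihilated by $j_\rho(I_H)$, where $I_H$ is
the left ideal generated by the handle slide relations.

Suppose that the components of a probe are simple closed curves on levels of
the collar, with $L$ above them. Then the $K_i$ are elements of $\A$, and
colouring by a polynomial is the same polynomial in $\A$. Comparing Taylor
coefficients in $\xi$ in Proposition~\ref{p:glue}, we get
\begin{equation}\label{eq:pair}
 \W(\rho;s,g)=\mathrm{const}\cdot\Big\langle\psi_{N'},\;
 j(L)\prod_i e^{-(j(\hat K_i)-s_i)^2}\,\psi_N\Big\rangle .
\end{equation}
The product is ordered by height and is expanded in $g$ by Duhamel's formula.

\section{Variation of the flat connection}\label{s:var}

Choose a smooth family of collar gauges over $X$. A compatible complex
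structure on $TX$ gives, through the Fock model, a bundle of Schwartz spaces
$\Sc$. Every symplectic connection on $TX$ lifts to it, uniquely up to a scalar
$1$-form.

\begin{proposition}\label{p:conn}
There is a connection $\nabla$ on $\Sc((g))$, of the form
$\nabla_x=-g^{-1}T_x+O(1)$, with the following properties.

$(1)$ $\nabla$ commutes with $j(a)$ for all $a\in\A$.

$(2)$ Along the connections that extend over a handlebody $H$,
$\nabla\psi_H$ is a classical $1$-form times $\psi_H$.

$(3)$ Transitions between two families of collar gauges intertwine their
connections, up to a classical $1$-form.

$(4)$ The curvature of $\nabla$ is $-g^{-2}\Omega$ plus a classical $2$-form.
\end{proposition}

\begin{proof}
Let $x\in V$, $\eta=\iota(x)$ and $\eps^2=0$. Put
\begin{equation}\label{eq:resum}
 \omega^\eps=\omega+\eps\,\omega*\eta*\omega,\qquad
 \iota^\eps(y)=\iota(y)+\eps\,\omega*[\eta,\iota(y)],
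\end{equation}
where each new term is the integral over one trivalent vertex with a leg
$\eta$. By Stokes' theorem these forms are closed for the flat connection
$\rho+\eps\eta$. The form $\omega*\eta*\omega$ is mild. Its boundary value is
basic, because the face where all three points collide vanishes by the
reflection argument. By Lemma~\ref{l:cluster},
$\omega^\eps=\pm\frac12(\iota^\eps\otimes\iota^\eps)\Pi$ for
$\pm(u_1-u_2)\ge 2R$. So \eqref{eq:resum} is a collar gauge for
$\rho+\eps\eta$, and $\iota^\eps$ identifies its $V$ with the old one.

On a piece, for $x\in\Lambda$, the same formulas with $\eta=\alpha(x)$ give a
gauge. There is one new term, in which the extra vertex lies near the compact
part and the edge runs far out. It replaces $\Lambda$ by the graph over
$\Lambda$ of the gradient of $\eps q$, where
$q(y)=\frac12\int_N\langle\eta,[\alpha(y),\alpha(y)]\rangle$. Thus
$\delta_\Lambda$ is replaced by $(1+\eps q)\delta_\Lambda$.

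The derivative $\partial_xZ$ is the sum over graphs with a marked leg $\eta$.
Sort them by the vertex at that leg. If it lies on $L$, we get the variation of
the holonomy. If it carries two more legs, we get $qZ$. If it carries a loop
edge, we get $b_0Z$ with $b_0$ classical. In all other cases we get the
variation of an edge or a leg under \eqref{eq:resum}. So, with a dot denoting
the coefficient of $\eps$,
\begin{equation}\label{eq:var}
 g^{-1}\partial_xZ=\dot Z+(q+b_0)Z,\qquad\text{that is,}\qquad
 \dot\psi_N=(g^{-1}T_x-b_0)\,\psi_N .
\end{equation}
For a cylinder, $T_x$ acts by commutator.

The chosen family gives a second collar gauge for $\rho+\eps\eta$. Let
$1+\eps U_x$ be the transition from it to \eqref{eq:resum}. The identifications
$\iota^\eps$ define a symplectic connection on $TX$; let $\nabla^0$ be a lift.
Set $\nabla_x=\nabla^0_x+U_x-g^{-1}T_x$. Then (1), (2) and (3) are
\eqref{eq:var} for a cylinder with a Wilson graph, a handlebody, and a
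transition. In (1) the scalar term is zero, as one sees by using the same gauge
for the empty graph.

By (3), the curvature may be computed in any family over
$\C[\eps_1,\eps_2]/(\eps_1^2,\eps_2^2)$. Apply \eqref{eq:resum} with $x_1$ and
then with $x_2$. The result is symmetric in the two vectors: its
$\eps_1\eps_2$-terms are the sums over all ways of attaching the two legs,
separately or through a common vertex. So in this family both displacements are
given by \eqref{eq:resum}, and $\nabla=d-g^{-1}T$. The curvature is
$g^{-2}[T_{x_1},T_{x_2}]=-g^{-2}\Omega(x_1,x_2)$.
\end{proof}

\section{Curve operators}\label{s:curve}

From now on the genus $\gamma$ of $\Sigma$ is large. We use the following
standard facts.

(F1) $X$ is connected and simply connected, and is the complement of a subset
of complex codimension at least $2$ in a projective variety \cite{AB,Fa}. So it
contains a closed surface on which $\Omega$ has non-zero integral. It carries
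the Chern-Simons line bundle $\Lb$, of curvature $\Omega$, on which mapping
classes act. A handlebody defines a parallel section $e^{2\pi iCS}$ along the
connections that extend over it, compatibly with gluing \cite{Fr}.

(F2) The quantum invariants extend to a unitary topological field theory
\cite{Tu,We}. Its space $V_r$ for $\Sigma$ has dimension
$(1+o(1))\,r^n\operatorname{vol}X$, the volume being that of $c_1(\Lb)^n/n!$
\cite{Fa,Wi2}. One unit of $2$-framing acts by $e^{2\pi ic/24}$, where
$c=(1-h^\vee/r)\dim G$.

The algebra $\A$ acts on $V_r$ for large $r$, and has an involution that gives
adjoints. Each element has bounded norm as $r\to\infty$, because braids act
unitarily and cups, caps and coupons have bounded norm. Every loop is
represented in $\Sigma\times I$ by a knot with one cup and one cap. With a
colour of dimension $d$, this knot has norm at most $d$.

Choose self-adjoint $B_1,\dots,B_p\in\A$ that generate $\A/h\A$. They embed the
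moduli space $\M(\Sigma)$ in $\R^p$. For $f\in C^\infty(\R^p)$, cut off outside
a large ball, put
\[
 \Op(f)=\int\hat f(\xi)\,e^{i\xi_1B_1}\cdots e^{i\xi_pB_p}\,d\xi .
\]
A \emph{symbol} is a formal series in $h$ of such functions.

\begin{lemma}\label{l:calc}
Modulo negligible operators, the $\Op(f)$ form a $*$-algebra containing $\A$.
Products and adjoints are given by series of differential operators, with the
usual leading terms. If the support of $f$ misses $\M(\Sigma)$, then $\Op(f)$
is negligible. On $X$ the calculus reduces to a Hermitian star product on
$C^\infty(X)[[h]]$.
\end{lemma}

\begin{proof}
For $a\in\A$ we have $\operatorname{ad}_{B_i}^Na\in h^N\A$. So the Taylor
expansion of $e^{i\xi B_i}ae^{-i\xi B_i}$ has remainder $O(|\xi h|^N)$.
Moreover, $a$ is an ordered polynomial in the $B_i$ modulo $h\A$. Reordering
exponentials by Duhamel's formula and iterating gives the first two assertions.

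A relation among the classical generators quantizes to an element of $h\A$. So
a multiple of a relation can be traded for a symbol of higher order in $h$.
This shows that $\Op(f)$ is negligible if the support of $f$ misses the real
points of the character scheme. At a real point outside $\M(\Sigma)$, some loop
has trace of modulus greater than the dimension $d$ of its colour. For the
corresponding knot $a$, the operator $d^2-a^*a$ is non-negative, but near this
point it is minus the square of an invertible self-adjoint symbol. Conjugating
by $\Op(f)$ shows again that $\Op(f)$ is negligible.

Near $X$ the relations cut out $X$ transversally, so all normal Taylor
coefficients of a symbol can be traded for powers of $h$. This gives a
bidifferential product on $C^\infty(X)[[h]]$. The same manipulations are valid
for Taylor series in the completion of $\A$ at each $\rho\in X$. By
\eqref{eq:j}, the maps $j_\rho$ detect the leading coefficient of any symbol.
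Hence the product is associative and compatible with the involution.
\end{proof}

We use the usual microlocal language \cite{Zw} for this calculus.

\begin{proposition}\label{p:model}
Near each point of $X$ there is a microlocally unitary map
$J:V_r\to L^2(\R^n)$ that carries $\A$ to semiclassical pseudodifferential
operators with parameter $h=1/r$. The principal symbol of $a$ is its classical
value in Darboux coordinates.
\end{proposition}

\begin{proof}
By the quantum Darboux theorem \cite{Fe}, the star product is locally the Moyal
product in self-adjoint symbols $x_i,p_i$ centred at the point. Put
$b_i=(x_i+ip_i)/\sqrt{2h}$. Let $P$ be self-adjoint, with symbol
$h\sum b_i^*b_i$ on a ball and at least $2\epsilon$ outside it. By ellipticity,
an eigenvector $v$ with eigenvalue $\lambda\le\epsilon$ is microlocalized in
the ball. So, up to negligible errors,
\[
 h\sum\|b_iv\|^2=\lambda\|v\|^2,\qquad Pb_iv=(\lambda-h)b_iv .
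\]
Descending at most $\epsilon/h$ steps, we find that these eigenvalues lie
within $O(h^\infty)$ of $h\mathbb N$. Let $F_l$ be the sum of the eigenspaces
near $hl$.

The map $v\mapsto l^{-1/2}\sum e_i\otimes b_iv$ is an approximate isometry
$F_l\to\C^n\otimes F_{l-1}$. Composing these maps gives
$J:F_l\to\operatorname{Sym}^l\C^n\otimes F_0$. By induction on $l$, the
commutation relations show that $J$ intertwines $b_i$ and $b_i^*$ with the
annihilation and creation operators, and hence is onto. Each step has norm at
most $1+O(h^\infty)$, so the errors only add. Thus $V_r$ is microlocally
$L^2(\R^n)\otimes F_0$, with $x_i$ and $p_i$ acting as usual. By Fourier
inversion, every symbol then acts by its Weyl quantization.

It remains to show that $m_r=\dim F_0$ is $1$ for large $r$. For $f$ supported
in the ball,
\[
 \tr\Op(f)=m_r\,r^n\Big(\int f\,d\mathrm{vol}+O(h)\Big).
\]
By (F2), $m_r$ is bounded. So for large $r$ it is the same on overlapping
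balls, and the formula holds for all $f\in C_c^\infty(X)$. Take $0\le f\le1$
with integral close to $\operatorname{vol}X$. Then $\|\Op(f)\|\le1+o(1)$, and
(F2) gives $m_r\le1$.

Let $v$ be the normalized vector of a handlebody. The number
$\langle v,av\rangle$ is a normalized invariant of $\#^\gamma S^2\times S^1$.
It is computed by projecting the strands through each sphere onto the trivial
summand. So it tends to the Haar integral of $a$ over $G^\gamma$. By polynomial
approximation the same holds for $\Op(f)$. This measure is positive on $X$, so
$m_r\ne0$ for large $r$.
\end{proof}

\section{Expansion theorem}\label{s:exp}

\begin{proof}[Proof of Theorem~$\ref{t:1}$]
Define $g$ as an asymptotic series in $r^{-1/2}$ by $h(g^2)=1/r$. By
Proposition~\ref{p:skein}, $g^{-2}=r+O(1/r)$. Scalars are now sequences of at
most polynomial growth, modulo negligible ones. For functions we impose these
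bounds locally uniformly on all derivatives.

\medskip
\textit{Step $1$}. We construct a line bundle that compares the two theories.
A \emph{zoom} at $\rho\in X$ is a sequence of linear maps $\Psi:\Sc\to V_r$,
polynomially bounded in some seminorm, such that
\[
 a\,\Psi=\Psi\,j_\rho(a)\qquad(a\in\A)
\]
in the sense of asymptotic expansions.

In the model of Proposition~\ref{p:model}, rescale a Schwartz function by
$r^{1/2}$ and move it to $\rho$ by a phase space translation. This gives a map
$\Psi^0$ that intertwines $a$ with the Taylor expansion $j^0(a)$ of its symbol.
Both $j_\rho$ and $j^0$ have the form \eqref{eq:j}. Adjoin to $\A$ the elements
$(a-a(\rho))/g$ and complete in $g$. Since $X$ is smooth at $\rho$, the result
modulo $g$ is generated by $V^*$ with the Weyl relations. So both maps extend
to isomorphisms onto $D[[g]]$, equal modulo $g$. All derivations of $D$ are
inner, and therefore $j_\rho=Qj^0Q^{-1}$ with $Q=1+O(g)$, which we can choose
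locally smooth in $\rho$. Then $\Psi^0Q^{-1}$ is a zoom.

Any zoom is microlocalized at $\rho$, because the $N$-th power of the maximal
ideal acts on it as $O(g^N)$. In the model it differs from $\Psi^0Q^{-1}$ by a
map that commutes with $D$, hence by a scalar. So the zooms form a line bundle
$\E$ over $X$, with our sequences as scalars. Each generator $\Psi$ has a dual
zoom $\Psi'$ into $V_r^*$, normalized by
$\langle\Psi'f',\Psi f\rangle=\langle f',f\rangle$.

\medskip
\textit{Step $2$}. We show that $g^{-2}=r$. This is the physicists' argument
that an integer level cannot be renormalized. Put
\[
 (\nabla\Psi)f=d(\Psi f)-\Psi(\nabla f).
\]
By Proposition~\ref{p:conn}(1) this is again a zoom, so we get a connection on
$\E$. The space $V_r$ does not depend on $\rho$. Hence the curvature of $\E$ is
$g^{-2}\Omega$ plus a classical form.

In the frame $\Psi^0Q^{-1}$ the connection form is $ir\lambda+O(1)$, with
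$\lambda$ real and the remainder a series in $g$. Indeed, the coefficient of
$g^{-1}$ is both a scalar and a homogeneous linear element of $D$, so it is
zero.

On the closed surface of (F1), the curvature of $\E\otimes\Lb^{-r}$ integrates
to an element of $2\pi i\mathbb Z$, up to a negligible error. This integral is
$(g^{-2}-r)\int\Omega+\mathrm{const}$, and $g^{-2}-r$ is a series in $1/r$
without constant term. All its coefficients must vanish.

\medskip
\textit{Step $3$}. We trivialize $\E\otimes\Lb^{-r}$. Call a section
\emph{admissible} if its covariant derivative is a classical $1$-form times the
section. The curvature is now classical. Integrating the non-classical part of
the connection form in Step~2 gives local admissible generators of polynomial
growth. Any two differ by a constant sequence times a classical function. Since
$X$ is simply connected, they continue to a generator $\mathbf s(\rho)$,
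defined at every point up to a factor in $\C^*$.

The group of mapping classes with $2$-framing acts on $V_r$. It also transports
collar gauges, which we bring back to the chosen family by transitions. By
Proposition~\ref{p:glue}(1), this gives an action on $\E$ up to classical
factors. By Proposition~\ref{p:conn}(3), it preserves admissibility. So the
group acts on $\mathbf s$ by a character $\chi$, with values in the invertible
sequences modulo $\C^*$.

The central generator acts by the ratio of the two framing factors. This is a
series in $1/r$ with non-zero constant term. The extension class is non-zero
\cite{At,Ha}, so a power of this generator is a product of commutators. Hence
the series is constant. Thus $\chi$ descends to the mapping class group, which
is perfect, and $\chi=1$.

\medskip
\textit{Step $4$}. We compare handlebodies. Let $v\in V_r$ be the vector of a
handlebody $H$, and $\Lambda_H\subset X$ its Lagrangian, which is connected.
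The ideal $I_H$ annihilates $v$, and its classical values generate the ideal of
the connections that extend over $H$.

In the model, make a linear symplectic change so that $\Lambda_H$ is the graph
of $d\varphi(x)$. By division, $I_H$ microlocally contains operators
$-ih\partial_l-b_l(x,h)$, with $b_l=\partial_l\varphi+O(h)$. Their commutators
are functions of $x$ that lie in this ideal. The Taylor series of such a
function annihilates the non-zero state $\psi_H$, read in the model, at every
point of $\Lambda_H$. So the function vanishes, and $\sum b_ldx_l$ is closed.
Solving these first order equations gives, microlocally,
\begin{equation}\label{eq:wkb}
 v=c_r\,e^{ir\varphi(x)}\big(a_0(x)+a_1(x)/r+\cdots\big),\qquad a_0\ne0 .
\end{equation}

For $\rho\in\Lambda_H$, the distribution $f'\mapsto\langle\Psi'f',v\rangle$ is
obtained by Taylor expansion of \eqref{eq:wkb}. It is a scalar times a series
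in $(D\delta_\Lambda)[[g]]$ annihilated by $j_\rho(I_H)$. The leading terms of
$g^{-1}j_\rho(I_H)$ include all linear functions vanishing on $\Lambda$, so
such a series is unique up to a scalar. Hence the distribution equals
$c\,\psi_H$, and $c\Psi$ is a section of $\E$ along $\Lambda_H$.

Now $v$ does not depend on $\rho$. Differentiating and using
Proposition~\ref{p:conn}(2), we see that $c\Psi$ is admissible. Therefore, up
to a factor in $\C^*$ at each point,
\begin{equation}\label{eq:kappa}
 c\,\Psi=\kappa_r\;\mathbf s\otimes e^{2\pi ir\,CS}
\end{equation}
for a sequence $\kappa_r$ independent of $\rho$. By Step~3 the same $\kappa_r$
serves for all handlebodies bounded by $\Sigma$, with any $2$-framing. For
handlebodies on the other side of $\Sigma$ we get a sequence $\kappa_r'$.

\medskip
\textit{Step $5$}. We glue. Choose a Heegaard splitting $M=H'\cup_\Sigma H$ of
large genus whose surface contains $K\cup L$ with its framing, and push $L$ up.
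Then
\[
 W_r(t)=\langle v',L\,\Gamma_t\,v\rangle,\qquad
 \Gamma_t=\prod_ie^{-r(K_i-t_i)^2}.
\]
The $l$-th derivative of each Gaussian is $O(r^{l/2})$, while an $l$-fold
commutator of $K_i$ with a symbol is $O(r^{-l})$. So $\Gamma_t$ does not enlarge
microsupports. By ellipticity, $v$ and $v'$ are microlocalized on the
connections that extend over $H$ and $H'$, and $\Gamma_t$ near $K=t$. Hence,
for $t$ near $t_0$, only small neighbourhoods of the points of
$K^{-1}(t_0)\subset\M$ contribute. These points lie in $X$. They are isolated
because $dK$ is injective, and so they are finite in number.

Near one of them, say $\rho$, choose the model so that both Lagrangians are
graphs. Write $\Gamma_t$ as a Gaussian average of $e^{ir\xi\cdot(K-t)}$; only
small $\xi$ matter. Applied to \eqref{eq:wkb}, this operator gives a function
of the same form, whose phase $\varphi(x,\xi)$ solves the Hamilton-Jacobi
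equation. So the contribution of $\rho$ is a scalar times an oscillatory
integral over $(x,\xi)$ with phase
\[
 \phi=\varphi(x,\xi)-\varphi'(x)-\xi\cdot t+\tfrac i4|\xi|^2 .
\]
At $\rho$, with $\xi=0$ and $t=t_0$, the Hessian is non-degenerate. Indeed, a
null vector has no $\xi$-component, by the imaginary part. Its $x$-component
then lies in $T\Lambda_H\cap T\Lambda_{H'}=H^1(M;E)$ and in the kernel of $dK$.

Stationary phase with a complex phase \cite{MS} now gives a scalar times
$e^{2\pi ir\Phi_\rho(t)}a_\rho(t,r)$, where
\[
 \operatorname{Im}\Phi_\rho(t)\ge c\inf_{x,\xi}
 \big(\operatorname{Im}\phi+|d_{x,\xi}\phi|^2\big).
\]
If this infimum is $\delta^2$, some point of $\Lambda_H$ is within $O(\delta)$
of $\Lambda_{H'}$, and its $K$-value is within $O(\delta)$ of $t$. The
\L ojasiewicz inequality for the two real algebraic Lagrangians gives (1).

At $t=K(\sigma)+gs$, the stationary phase expansion is obtained by Taylor
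expanding all factors at $\sigma$ and integrating term by term. This replaces
$v$ and $v'$ by the distributions of Step~4, and elements of $\A$ by their
images under $j_\sigma$. By \eqref{eq:pair} and \eqref{eq:kappa}, the result is
\begin{equation}\label{eq:almost}
 \kappa_r\kappa_r'\;C(\sigma)\,e^{2\pi ir\,CS(\sigma)}\,\W(\sigma;s,g),
\end{equation}
with $C(\sigma)\ne0$ classical and the same for all Wilson graphs in the
collar. It remains to prove that $\kappa_r\kappa'_r$, which depends only on the
genus, is a non-zero constant. The scalar in front of $a_\rho$ then has an
asymptotic expansion, by \eqref{eq:almost} at $s=0$ for the empty link, and can
be absorbed.

\medskip
\textit{Step $6$}. We determine $\kappa_r\kappa'_r$ on $F\times S^1$, where $F$
is a fixed surface of large genus. Choose standard generators of $\pi_1F$,
oriented so that the products of two or three generators from distinct handles,
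in increasing order, are simple curves. Place these curves on distinct levels
and assign to each the adjoint character. This is our probe.

We claim that $K$ is an immersion at some point of $X(F)$. Take $\rho$ trivial
on one generator of each handle, and such that each of three disjoint groups of
handles has adjoint holonomies spanning $\operatorname{End}\g$. Suppose that a
first order deformation preserves $\tr(xy)$ and $\tr(xyz)$ for our products.
The first condition gives one linear map $\Delta$ of $\operatorname{End}\g$,
skew for the trace form, with $\dot x=\Delta x$ for all generators. The second
makes $\Delta$ a derivation, hence inner. So the cocycle is a coboundary in
$\operatorname{End}\g$, and therefore in its direct summand $\g$. This proves
the claim.

The points of $\M(F)$ that lie outside $X(F)$, or where $K$ is not an
immersion, thus form a semialgebraic set of lower dimension. Choose
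$t_0\in K(X(F))$ outside its image. Then $K^{-1}(t_0)\subset\M(F\times S^1)$
consists of finitely many $\rho\in X(F)$, each with every central holonomy
along $S^1$. All these connections are regular and have $CS=0$.

For $a\in\A(F)$, the invariant $W_r(t_0)$ with $L=a$ is the trace of
$a\Gamma_{t_0}$ on $V_r(F)$. By Proposition~\ref{p:model} and Step~1 it equals
\[
 \sum_\rho\theta_\rho(a),\qquad
 \theta_\rho(a)=\tr_\Sc\Big(j_\rho(a)\prod_ie^{-j_\rho(\hat K_i)^2}\Big).
\]
On the other hand, cut $F\times S^1$ into two cylinders and apply
\eqref{eq:pair} with $S=F\sqcup\bar F$. This shows that $\W$ at $s=0$ is a
classical multiple of $\theta_\rho(a)$, for each central holonomy. So
\eqref{eq:almost}, for a Heegaard splitting of any large genus, gives
\[
 \sum_\rho\theta_\rho(a)=\kappa_r\kappa_r'\sum_\rho C'_\rho\,\theta_\rho(a)
\]
with classical $C'_\rho$. Modulo $g$, the number $\theta_\rho(a)$ is a non-zero
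multiple of $a(\rho)$. Apply the identity to finitely many $a$ that separate
the points $\rho$, using one Heegaard surface for all of them. We get
$\kappa_r\kappa_r'C'_\rho=1$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{t:2}$]
Let $\rho$ have dense holonomy. Suppose that all characters of all loops agree
at $\rho$ and $\rho'$. Then the closure of the image of $(\rho,\rho')$ is the
graph of an automorphism of $G$ that preserves conjugacy classes. Such an
automorphism is inner, so $\rho'=\rho$ in $\M$.

Suppose next that a cocycle annihilates the differentials of all characters of
all loops. The corresponding representation in $G\ltimes\g$ is then not Zariski
dense. As $\g$ is irreducible, its closure is a conjugate of $G$, and the
cocycle is a coboundary.

By the Noetherian property, a finite probe $K^0$ therefore separates $\rho_0$
from all other points and makes it regular. The flat connections on $M\#M_0$
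that extend $\rho_0$ form the compact set $\operatorname{Hom}(\pi_1M,G)$, and
all have dense holonomy. So a finite probe $K^1$ makes all of them regular.
Formula \eqref{eq:all} follows from \eqref{eq:W} and the connected sum formula
for $Z_r$. The integrand is exponentially small for $t^1$ outside a bounded
set.

By Theorem~\ref{t:1}(1), only points within $r^{-1/2p}$ of the image of the
moduli space contribute. There $\Phi_\rho$ and $a_\rho$ may be replaced, to any
order, by their Taylor polynomials at a nearest point. By
Theorem~\ref{t:1}(2), these polynomials are read off from $\W$, up to the
factor $C(\sigma)$. For the empty link $C(\sigma)=a_{\rho,0}(K(\sigma))$, and
the logarithmic derivative of $a_{\rho,0}$ is also read off from $\W$.
Integrating along semialgebraic paths determines $C$ up to one constant on each
component. Since $G$ is connected, the components of
$\operatorname{Hom}(\pi_1M,G)$ correspond to those of $\M$.
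\end{proof}

\section{Examples}\label{s:ex}

Let $G=SU(N)$. The traces of finitely many loops generate the coordinate ring
of the character scheme. So one probe separates all flat connections and makes
every irreducible one regular. Restricting the integral \eqref{eq:W} to a
neighbourhood of $K(\mathcal C)$ then defines the contribution of a component
$\mathcal C$ of $\M$ that consists of irreducible connections.

First let $\mathcal C=\{\rho\}$ be acyclic, as in \cite{MN}. There is no
variable $y$, and integrating \eqref{eq:def} over $s$ sets $\xi=0$. The
contribution is therefore asymptotic to
\[
 C\,e^{2\pi i(k+N)\,CS(\rho)}\;Z(L)\big|_{g^2=1/(k+N)},
\]
where $Z(L)$ is the Axelrod-Singer series \eqref{eq:Z} with Wilson lines. Its
graphs without trivalent vertices are those of the Gaussian model studied in
\cite{MN}.

Next let $\mathcal C$ be a manifold of dimension $d$ with tangent spaces
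$H^1(M;E)$. Then $\operatorname{Im}\Phi$ has a non-degenerate minimum along
$K(\mathcal C)$. Let $\nu_\sigma$ be the normal space of $K(\mathcal C)$ in
$\R^m$, and $J_\sigma$ the Jacobian of the normal exponential map. The
contribution is asymptotic to
\[
 \pi^{-m/2}\,r^{d/2}\,e^{2\pi ir\,CS(\mathcal C)}\int_{K(\mathcal C)}C(\sigma)
 \int_{\nu_\sigma}\W(\sigma;s,g)\,J_\sigma(gs)\,ds\,d\sigma,\qquad g^2=1/r .
\]
Each coefficient is thus an integral over the moduli space of finitely many
Feynman integrals.

\end{document}
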